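\documentclass[12pt]{amsart}
\usepackage{amsmath, amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\cost}{cost}
\def \R {\mathbb{R}}
\def \Z {\mathbb{Z}}
\def \Q {\mathbb{Q}}
\def \E {\mathbb{E}}
\def \P {\mathbb{P}}
\def \DD {\mathcal{D}}
\def \FF {\mathcal{F}}
\def \LL {\mathcal{L}}
\def \NN {\mathcal{N}}
\def \OO {\mathcal{O}}
\def \PP {\mathcal{P}}
\def \SS {\mathcal{S}}
\def \ZZ {\mathcal{Z}}
\def \e {\varepsilon}
\def \l {\lambda}
\newcommand{\pr}[2]{\langle {#1} , {#2} \rangle}

\begin{document}

\title[Random sign matrices below the exponential scale]
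{The determinant and the smallest singular value of a random sign matrix
below the exponential scale}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
  We show that the determinant of an $n \times n$ matrix $A$ of independent random signs
  takes any given nonzero value with probability at most
  $2^n (n!)^{-1/2} e^{o(n)} = n^{-(1/2+o(1))n}$.
  This is optimal up to the factor $e^{o(n)}$, and it confirms a conjecture of Vu.
  The same argument removes the additive exponential term from the tail estimate for the
  smallest singular value: $\P(0 < s_n(A) \le \e/\sqrt{n}) \le C \e^{1-o(1)}$,
  uniformly over all $\e \in (0,1)$.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Invertibility of random matrices}

Let $A$ be an $N \times n$ matrix, $N \ge n$, with singular values
$s_1(A) \ge \cdots \ge s_n(A)$. Suppose its entries are i.i.d.\ centered subgaussian
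random variables of unit variance. Rudelson and Vershynin \cite{RV1, RV2} proved that
\begin{equation}  \label{RV}
  \P \big( s_n(A) \le \e (\sqrt{N} - \sqrt{n-1}) \big) \le (C\e)^{N-n+1} + e^{-cN},
  \qquad \e > 0.
\end{equation}
The first term is what one expects from a continuous distribution. The second term must be
there because a matrix with discrete entries can be exactly singular.

This paper is about the events that are hidden by the second term. We work with the basic
discrete model: from now on $A$ is an $n \times n$ matrix whose entries are independent and
uniform in $\{-1,1\}$.

\subsection{The singularity term}

Koml\'os \cite{Ko} showed that $A$ is singular with probability $o(1)$.
An exponential bound was found by Kahn, Koml\'os and Szemer\'edi \cite{KKS}, and was improved
in \cite{TV, BVW}. Tikhomirov \cite{Ti} obtained the correct rate $(1/2+o(1))^n$, and
Hu, Song and Wu \cite{HSW} the asymptotics $(2+o(1)) n^2 2^{-n}$.
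The first term in \eqref{RV} has also been sharpened. After the work of Sah, Sahasrabudhe and
Sawhney \cite{SSS}, He and Cheng \cite{HC} proved the Spielman--Teng conjecture, and
Gong \cite{Go} established it in the form
\begin{equation}  \label{ST}
  \P \big( s_n(A) \le \e/\sqrt{n} \big) \le \e + (1/2+o(1))^n .
\end{equation}

The additive term here is optimal, since two rows of $A$ can coincide. However,
a {\em nonsingular} sign matrix can have $s_n(A)$ as small as $n^{-(1/2+o(1))n}$, as Alon and Vu
\cite{AV} showed. Estimate \eqref{ST} does not distinguish between the scales from $2^{-n}$
down to $n^{-n/2}$.

\subsection{Values of the determinant}

The same barrier appears for the determinant. Typically $|\det A| = n^{(1/2+o(1))n}$ \cite{TV},
and $\log|\det A|$ obeys a central limit theorem \cite{NV}. One expects no integer other than
zero to be a preferred value, and Vu \cite{Vu} conjectured that
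\begin{equation}  \label{conjecture}
  \P (\det A = x) \le n^{-(1/2+o(1))n} \qquad \text{for every } x \ne 0.
\end{equation}
The best bounds known to us are exponential in $n$; see \cite{Vu, HKS}.
A much weaker conjecture from \cite{Vu} says that $\det A$ takes superexponentially many values.
Shah \cite{Sh} constructed $c2^n/n$ of them.

\subsection{New result: passing below the exponential scale}

We prove \eqref{conjecture}, with the correct exponential factor. Throughout, $n \ge 2$ and
$$
  \eta := n^{0.9} \log^2 n .
$$

\begin{theorem}[Determinant]  \label{t: det}
  For every $x \ne 0$,
  $$
  \P (\det A = x) \le \frac{2^n}{\sqrt{n!}} \; e^{C\eta},
  $$
  where $C$ is an absolute constant.
\end{theorem}

Only the factor $e^{C\eta}$ can be improved. Indeed, $\det A$ is a multiple of $2^{n-1}$,
it is nonzero with probability $1-o(1)$, and $\E (\det A)^2 = n!$. So some nonzero value has
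probability at least $c 2^n/\sqrt{n!}$. The theorem also shows that $\det A$ takes at least
$2^{-n} \sqrt{n!} \, e^{-o(n)}$ different values.

\begin{theorem}[Smallest singular value]  \label{t: sn}
  For every $\e > 0$,
  $$
  \P \big( 0 < s_n(A) \le \e \big) \le \e \, e^{C\eta},
  $$
  where $C$ is an absolute constant.
\end{theorem}

Using \eqref{RV} for $\e \ge e^{-cn}$ and Theorem~\ref{t: sn} for smaller $\e$, we obtain
$$
  \P \big( 0 < s_n(A) \le \e/\sqrt{n} \big) \le C \e^{1 - C n^{-0.1} \log^2 n}
  \qquad \text{for all } \e \in (0,1).
$$
Thus exact singularity is the only reason for the additive term in \eqref{ST}, up to
a factor $\e^{-o(1)}$ in the main term.

Both theorems hold for uniform $0/1$ matrices as well. We have not optimized the exponent $0.9$.
We do not obtain the analogue of Theorem~\ref{t: sn} with the power $\e^{N-n+1}$ for
rectangular matrices.

\subsection{Entropy, additive structure, and compression}

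The usual approach to these problems fixes all rows but one and bounds a small ball
probability for the remaining row. A row takes only $2^n$ values, so this step cannot give a
probability below $2^{-n}$. We use Shannon entropy instead.

Pass to a $0/1$ matrix $M$, and condition it on an event $|\det M| = x$ of probability
$e^{-K}$. The goal is to show that $K$ is essentially at least
$\Lambda \approx \log (2^{-n}\sqrt{n!})$. We do this by estimating the same entropy from
both sides.

\medskip

The lower bound comes from {\em additive structure}. Fix a large submatrix, the core, and
consider the minors that contain it. Modulo the core rows, any further row of $M$ and any
coordinate vector becomes a point of a lattice. Enlarging the core by one row and one column
changes the entropy of the minors very little on average. Together with transposition symmetry,
this shows that a full row has hardly more entropy than a single coordinate vector.
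But changing an entry adds a coordinate vector to the row, so the distribution of this lattice
point has small doubling. It follows that a combination $\sum_j 2^{j-1} \xi_j$ of $2\log_2 n$
rows has about the same entropy again. Such a combination carries enough random bits for a
direct count, which gives entropy at least $\Lambda$. This is done in Section~\ref{s: minors}.
In Section~\ref{s: inverse} we conclude that a short piece of a row of $M^{-1}$ has entropy
at least $\Lambda - O(\eta)$, even given many other such pieces.

\medskip

The upper bound comes from {\em compression}. Resample a small corner of $M$, keeping the
condition on the determinant. The new corner carries information at most $K$ about $M$, yet it
gives a linear equation which nearly determines our piece of $M^{-1}$.
This is done in Section~\ref{s: compression}, and the theorems follow in
Section~\ref{s: completion}.

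\medskip

Several ingredients are borrowed. The inequalities for entropies of sums go back to
Kaimanovich and Vershik \cite{KV}, Ruzsa \cite{Ru} and Tao \cite{Tao}, and the binary treatment
of dilates to Bukh \cite{Bu}. Obtaining approximate independence by conditioning on a few more
variables is the pinning argument of \cite{Mo, RT}. The effect of extra random columns on a
cokernel was studied by Nguyen and Wood \cite{NW}, and our count of lattices is a crude form of
Schmidt's \cite{Sc}.

\section{Notation and preliminaries}

The letters $C, c$ stand for positive absolute constants whose values may change, and
logarithms are natural. We assume that $n$ is large, since for bounded $n$ both theorems hold
with a suitable $C$.

\subsection{Entropy}

We write $H$ for entropy and $I$ for mutual information, and use their standard properties
\cite{CT}. An event is {\em negligible} if its probability is $O(n^{-10})$. All our random
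variables are functions of $O(n^2)$ binary digits, so changing them on a negligible event changes
entropies by $O(1)$.

Upper bounds will be obtained as follows. If, given $\FF$ and an auxiliary variable $V$, there
are at most $\NN$ possible values of $Z$, then
\begin{equation}  \label{encoding}
  H(Z \mid \FF) \le H(V) + \E \log \NN .
\end{equation}

\begin{lemma}[Entropy of sums]  \label{sums}
  For random variables $Z_1, Z_2, Z_3$ in an abelian group,
  \begin{align}
    H(Z_1 - Z_2) &\le H(Z_1 - Z_3) + H(Z_2 - Z_3) - H(Z_3) + I(Z_3; Z_1, Z_2),
      \label{triangle} \\
    H(Z_1 + Z_2 + Z_3) &\le H(Z_1 + Z_2) + H(Z_2 + Z_3) - H(Z_2) \label{three} \\
      &\qquad + I(Z_2; Z_1) + I(Z_3; Z_1, Z_2). \notag
  \end{align}
  The same holds conditionally on any further random variable.
\end{lemma}

\begin{proof}
If $V_0$ is a function of $V_1$ and also a function of $V_2$, then submodularity gives
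$H(V_0) + H(V_1,V_2) \le H(V_1) + H(V_2)$. For \eqref{triangle}, take
$V_1 = (Z_1-Z_3, Z_2-Z_3)$ and $V_2 = (Z_1,Z_2)$. For \eqref{three}, take
$V_1 = (Z_1+Z_2, Z_3)$ and $V_2 = (Z_1, Z_2+Z_3)$.
\end{proof}

\subsection{Distance to a subspace}

The next two facts are well known \cite{Od, TV}.

\begin{lemma}[Distance]  \label{distance}
  Let $\xi$ be uniform in $\{0,1\}^N$, and let $E$ be a fixed subspace of codimension $d$.
  Over any field, $\P(\xi \in E) \le 2^{-d}$. Over $\R$,
  $$
  \P \big( \dist(\xi,E) \le \tfrac12 \sqrt{d} - u \big) \le C e^{-cu^2}, \qquad u > 0.
  $$
\end{lemma}

\begin{proof}
A vector of $E$ is determined by a suitable set of $N-d$ coordinates, which gives the first
claim. For the second, $\E \dist(\xi,E)^2 \ge d/4$. By Talagrand's inequality \cite{Tal},
a convex $1$-Lipschitz function on $\{0,1\}^N$ deviates from its median by $u$ with probability
at most $4e^{-u^2/4}$. In particular the median of $\dist(\xi,E)$ is at least
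$\frac12\sqrt{d} - C$, and the claim follows.
\end{proof}

\subsection{Real and $p$-adic norms}

A {\em place} $\nu$ is a prime $p$ or the symbol $\infty$. We equip $\Q_\infty^d = \R^d$ with the
Euclidean norm, and $\Q_p^d$ with the maximum of the $p$-adic absolute values of the coordinates.
These norms and the corresponding operator norms are denoted $\|\cdot\|_\nu$.
The isometries are the orthogonal matrices and the elements of $GL_d(\Z_p)$, respectively. Put
$$
  s_{\nu,i}(Z) := \min \{ \|Z - Z'\|_\nu : \; \rank Z' < i \}.
$$
Then $s_{\nu,i}(PZQ) \le \|P\|_\nu \, s_{\nu,i}(Z) \, \|Q\|_\nu$. By the singular value
decomposition or the Smith normal form, isometries on the two sides bring $Z$ to a diagonal
matrix whose entries have absolute values $s_{\nu,i}(Z)$.

The notation $\alpha \lesssim_\nu \beta$ means $\alpha \le \beta$ if $\nu$ is a prime, and
$\alpha \le n^C \beta$ if $\nu = \infty$.

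\begin{lemma}[Rational points in boxes]  \label{boxes}
  For each place $\nu$, let $U_\nu$ be an isometry of $\Q_\nu^d$, let $z_\nu \in \Q_\nu^d$, and
  let $\rho_{\nu,1}, \ldots, \rho_{\nu,d} \ge 1$. The number of $z \in \Q^d$ such that
  $|(U_\nu z - z_\nu)_i|_\nu \le \rho_{\nu,i}$ for all $\nu$ and $i$ is at most
  $(3\sqrt{d})^d \prod_{\nu,i} \rho_{\nu,i}$.
\end{lemma}

\begin{proof}
The conditions at the primes confine $z$ to at most $\prod_{p,i} \rho_{p,i}$ cosets of $\Z^d$.
The unit cubes centered at the admissible points of one coset have disjoint interiors, and they
lie in a real box with sides $2\rho_{\infty,i} + \sqrt{d}$. Compare the volumes.
\end{proof}

\section{Conditioning and padding}

For an $n \times n$ matrix $M$ with entries $0$ and $1$, define
$$
  \Lambda(M) := \sum_{i=1}^n \log \max \big( s_i(M), n^{-2} \big).
$$
Note that $-2n \log n \le \Lambda(M) \le n \log n$. Both of our theorems will be derived from the
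following statement.

\begin{theorem}[Cost of fixing the determinant]  \label{t: cost}
  Let $x$ be a positive integer. Let $\SS$ be a nonempty set of $n \times n$ matrices with entries
  $0$ and $1$ and with determinant $\pm x$, which is closed under permutations of rows,
  permutations of columns, and transposition. Let $M$ be uniform in $\SS$, and put
  $K := \log(2^{n^2}/|\SS|)$. Then
  $$
  K \ge \E \Lambda(M) - C\eta .
  $$
\end{theorem}

Until Section~\ref{s: completion}, $M$ is this random matrix. We may assume that
\begin{equation}  \label{K small}
  K \le n \log n .
\end{equation}
The probability of any event for $M$ is at most $e^K$ times its probability for a uniform $0/1$
matrix. Let $K_j := n \log 2 - H(\text{row } j \mid \text{rows } 1,\ldots,j-1)$. These numbers are
nonnegative and add up to $K$. They are nondecreasing because the rows are exchangeable, so
\begin{equation}  \label{Kj}
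  K_j \le K/(n-j+1).
\end{equation}
We fix the parameters
$$
  q = \lceil n^{0.6} \rceil, \quad a_0 = \lceil n^{0.7} \rceil, \quad
  b_0 = \lceil n^{0.8} \rceil, \quad T = \lceil n^{0.9} \rceil, \quad
  k = \lceil 2 \log_2 n \rceil .
$$

Submatrices of $M$ may be degenerate, over $\R$ or modulo a prime. We repair this by
attaching $q$ independent rows and columns.

\begin{definition}[Defect and completeness]
  Let $B$ be an integer matrix with $R$ rows. It has {\em defect at most $s$} if its rank modulo
  every prime is at least $R-s$, and $s_{R-s}(B) \ge n^{-2}$. It is {\em complete} if its
  columns generate $\Z^R$ and $s_R(B) \ge n^{-4}$.
\end{definition}

At every place, a complete matrix has a right inverse of norm $\lesssim_\nu 1$.

\begin{lemma}[Small defect]  \label{defect}
  Fix an $R \times N$ submatrix $B$ of $M$ or of $M^t$, where $n/2 \le R \le N+1$. Outside a
  negligible event, $B$ has defect at most $s := \lceil n^{0.55} \rceil$.
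\end{lemma}

\begin{proof}
By \eqref{K small}, it suffices to bound the probability of failure by $e^{-cs^2}$ for a uniform
$0/1$ matrix. If the rank modulo $p$ is below $R-s$, then some $s$ rows lie in the span of the
other $R-s$ rows, which has codimension at least $s-1$. By Lemma~\ref{distance} this has
probability at most $n^s 2^{-s(s-1)}$. Sum over $p \le n^n$. Larger primes divide no nonzero
minor, so for them the rank is at least the rank modulo $2$.

If $s_{R-s}(B) < n^{-2}$, then $\|B^t w\|_2 \le n^{-2}\|w\|_2$ on a subspace of dimension $s$.
Take a basis of this subspace, and a set $J$ of $s$ coordinates on which its minor is largest.
By Cramer's rule, there is another basis that restricts to the standard basis on $J$ and has all
entries bounded by $1$. Hence each row indexed by $J$ is within distance $n^{-3/2}$ of the span
of the rows outside $J$. By Lemma~\ref{distance} this has probability at most
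$n^s (Ce^{-cs})^s$.
\end{proof}

\begin{lemma}[Padding]  \label{padding}
  Let $B$ be a fixed integer matrix with $R \le n$ rows, with entries bounded by $2$, and with
  defect at most $s \le 2n^{0.55}$. Let $Y$ be a uniform $R \times q$ matrix with entries $0$
  and $1$. Outside a negligible event, $(B,Y)$ is complete.
\end{lemma}

\begin{proof}
Over any field, each new column leaves a given proper subspace with probability at least $1/2$.
So for a fixed field, $\lfloor q/2 \rfloor$ columns raise the rank of $B$ to $R$ with probability
at least $1 - e^{-cq}$. Use the first half of $Y$ for the field $\Q$. This produces a nonzero
$R \times R$ minor, which has $O(n \log n)$ prime divisors. Use the second half of $Y$ for each of
these primes. Then the columns generate $\Z^R$.

Let $E$ be spanned by the left singular vectors of $B$ with singular values below $n^{-2}$, so
$\dim E \le s$. For a unit vector $w$, the Paley--Zygmund inequality shows that each coordinate
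of $Y^t w$ has absolute value at least $c$ with probability at least $c$. Thus
$\P(\|Y^t w\|_2 \le 1) \le e^{-cq}$. The unit sphere of $E$ has a $\frac{1}{4n}$-net of size
$(Cn)^s$, and $\|Y\| \le n$. So outside a negligible event, $\|Y^t w\|_2 \ge \frac34 \|w\|_2$ on
$E$. Now let $w \in \R^R$ be any unit vector. If $\dist(w,E) \ge \frac1{4n}$, then
$\|B^t w\|_2 \ge n^{-4}$. Otherwise $\|Y^t w\|_2 \ge 1/4$.
\end{proof}

From now on $X$ and $Y$ are uniform $0/1$ matrices of sizes $q \times n$ and $n \times q$,
independent of each other and of $M$. The {\em padded matrix} is
$$
  \widetilde{M} := \begin{pmatrix} 0 & X \\ Y & M \end{pmatrix}.
$$
Its first $q$ rows and columns are the {\em padding lines}. Its distribution is invariant under
transposition and under permutations of the other rows and columns.

\section{Minors and additive structure}  \label{s: minors}

\begin{definition}[Marked minors]
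  Keep in $\widetilde{M}$ the padding lines, the first $r$ rows of $M$, and the first $t$ columns
  of $M$. The padding lines, the first $a$ rows of $M$, and the first $b$ columns of $M$ are
  called {\em marked}. The other kept lines form the {\em core}. Let $\DD(r,t,a,b)$ be the list of
  all minors of the kept matrix that contain every core row and every core column, and put
  $$
  F(r,t,a,b) := H \big( \DD(r,t,a,b) \big).
  $$
\end{definition}

By symmetry it does not matter which lines of $M$ are kept or marked, and
\begin{equation}  \label{transpose}
  F(r,t,a,b) = F(t,r,b,a).
\end{equation}
Throughout this section we fix $r,t,a$ with
$$
  n - 2T \le r \le t \le \min(r+1,n), \qquad a \le 3b_0 .
$$

\subsection{The lattice of minors}

Let $N = q+t$, and regard rows of $\widetilde{M}$, restricted to the kept columns, as vectors in
$\Z^N$. Let $e_1,\ldots,e_t$ be the coordinate vectors of the kept columns of $M$.
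Let $B$ consist of the $R = r-a$ core rows. Let $\Pi$ consist of the $q+a$ marked rows and the
coordinate vectors of the $q$ padding columns. Put $d = N-R$. Up to fixed signs,
$\DD(r,t,a,b)$ is the list of determinants
$$
  \det(B; y_1, \ldots, y_d),
$$
where the appended rows $y_i$ are chosen among the rows of $\Pi$ and $e_1,\ldots,e_b$.

Call the configuration {\em regular} if two matrices are complete: $B$, and the
$t \times (q+r)$ matrix whose rows are the kept non-padding columns.
By Lemmas~\ref{defect} and~\ref{padding}, irregularity is negligible. In the regular case
the rows of $B$ and $\Pi$ generate $\Z^N$, and
\begin{equation}  \label{Pi injective}
  \|v\|_2 \le n^C \|\Pi v\|_2 \qquad \text{for } v \in \ker B .
\end{equation}
Define the lattice $\LL := \Pi (\Z^N \cap \ker B) \subset \Z^{2q+a}$, of rank $d$. For
$y \in \Z^N$, let $\widehat{y}$ be the vector in the span of $\LL$ such that
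$$
  \pr{\widehat{y}}{\Pi v} = \pr{y}{v} \qquad \text{for all } v \in \ker B .
$$
In the irregular case put $\LL = \{0\}$ and $\widehat{y} = 0$. The map $y \mapsto \widehat{y}$ is
always additive.

\begin{lemma}[Lattice of minors]  \label{lattice}
  In the regular case the following hold.
  \begin{enumerate}
    \item $\widehat{y} = 0$ if and only if $y$ is an integer combination of the rows of $B$.
    \item The list $\DD(r,t,a,b)$, up to a common sign, and the tuple
      $(\LL, \widehat{e}_1, \ldots, \widehat{e}_b)$ determine each other. This remains true if we
      add one more marked row $\xi$ to the matrix and $\widehat{\xi}$ to the tuple.
    \item All $\widehat{y}$ with $\|y\|_2 \le n$ lie in a set of size $n^{Cn}$ determined by $\LL$.
    \item There are at most $\exp(C(q+a) n \log n)$ possibilities for $\LL$.
  \end{enumerate}
  In particular, $F(r,t,a,b) \le C(q+a+b) \, n \log n$.
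\end{lemma}

\begin{proof}
Since $B$ has an integer right inverse, its row lattice contains every integer point of its row
space. This gives (1). For the same reason, $\Z^N \cap \ker B$ has a basis $v_1,\ldots,v_d$ with
\begin{equation}  \label{minors as dets}
  \det(B; y_1,\ldots,y_d) = \det \big( \pr{y_i}{v_j} \big)_{i,j \le d}
  \qquad \text{for all } y_1,\ldots,y_d .
\end{equation}
Thus $\DD(r,t,a,0)$ is the vector of Pl\"ucker coordinates of $\LL$, and the covolume of $\LL$
is at most $n^{Cn}$. Moreover, $\LL$ contains every integer point of its span: if $v \in \ker B$
and $\Pi v$ is integral, then $v$ is integral, because the rows of $B$ and $\Pi$ generate $\Z^N$.
So $\LL$ is determined by its span. Now (2) follows from \eqref{minors as dets} and Cramer's rule.

The dual lattice $\LL^*$ is the orthogonal projection of $\Z^{2q+a}$ onto the span of $\LL$.
Hence its covering radius is at most $n$, and its covolume is at least $n^{-Cn}$. We have
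$\widehat{y} \in \LL^*$, and $\|\widehat{y}\|_2 \le n^C$ by \eqref{Pi injective}. A comparison
of volumes gives (3).

By Minkowski's second theorem, $\LL$ contains $d$ independent vectors whose norms have product at
most $d^{d/2} n^{Cn}$. There are $(Cn\log n)^d$ ways to prescribe these norms within factors of
$2$, and at most $(3\rho)^{2q+a}$ integer vectors of norm at most $\rho$, for $\rho \ge 1$.
This proves (4).
\end{proof}

\subsection{Rows and coordinate vectors}

The next result is the heart of the proof. The quantity $\gamma$ in it compares the entropy of a
new row with that of a coordinate vector.

\begin{proposition}[Small doubling]  \label{doubling}
  Assume also that $r \le n - a_0$. For $a_0 \le b \le 2b_0$, let
  $$
  \gamma := F(r+1,t,a+1,b) - F(r,t,a,b+1).
  $$
  There are numbers $\e_b = \e_b(r,t,a) \ge 0$, whose average over any $a_0$ or more consecutive
  values of $b$ is at most $C n^{0.8} \log^2 n$, such that
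  \begin{gather}
    \gamma \ge - C \e_b, \label{monotone} \\
    F(r,t,a,b+1) \ge b \big( \E \Lambda(M) - Ck(|\gamma| + \e_b) - CT \log n \big).
      \label{full entropy}
  \end{gather}
\end{proposition}

\begin{proof}
Let $\xi_1, \ldots, \xi_k \in \Z^N$ be the rows of $\widetilde{M}$ that correspond to rows
$r+1, \ldots, r+k$ of $M$, and write $\xi = \xi_1$. Let
$\PP := (\LL, \widehat{e}_1, \ldots, \widehat{e}_b)$, and let $H_\PP$ and $I_\PP$ denote entropy
and information conditional on $\PP$. Put
$$
  g := H_\PP(\widehat{\xi}), \qquad h := H_\PP(\widehat{e}_{b+1}).
$$
By Lemma~\ref{lattice}(2), $\gamma = g - h + O(1)$. A permutation of the kept columns of $M$
preserves $\LL$ and every $\widehat{\xi}_j$, and it permutes the $\widehat{e}_j$. So the
$\widehat{e}_j$ are exchangeable given $\LL$ and the $\widehat{\xi}_j$. The chain rule then gives
\begin{equation}  \label{F via h}
  F(r,t,a,b+1) \ge bh - O(1).
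\end{equation}

\smallskip
{\em Step 1: approximate independence.} Let
$$
  \iota_b := I_\PP \big( \widehat{e}_{b+1} \, ; \, \widehat{e}_{b+2}, \widehat{e}_{b+3},
    \widehat{\xi}_1, \ldots, \widehat{\xi}_k \big),
  \qquad \e_b := \iota_b + n^{0.8} \log^2 n .
$$
By exchangeability we may replace $\widehat{e}_{b+2}, \widehat{e}_{b+3}$ here with
$\widehat{e}_{t-1}, \widehat{e}_t$. By the chain rule and Lemma~\ref{lattice}(3),
$$
  \sum_{b \le 2b_0} \iota_b
  \le H \big( \widehat{e}_{t-1}, \widehat{e}_t, \widehat{\xi}_1, \ldots, \widehat{\xi}_k
    \mid \LL \big) \le Ckn \log n .
$$
This proves the claim about averages. We write $\e = \e_b$ below.

Each of $\widehat{e}_{b+1}, \widehat{e}_{b+2}, \widehat{e}_{b+3}$ shares information $\iota_b$ with
the other two together with all the $\widehat{\xi}_j$. Multiplying these three vectors by
arbitrary random signs changes their entropies and informations by $O(1)$. Consequently, all
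information terms that come from Lemma~\ref{sums} below are $O(\e)$. Let $U_1, U_2, U_3$ be
these three vectors multiplied by uniform signs, independent of each other and of everything else.

\smallskip
{\em Step 2: changing one entry.} Condition on the padding, on the first $r$ rows of $M$, and on
the entries of row $r+1$ of $M$ in columns beyond $b+2$. By \eqref{Kj}, the first $b+2$ entries of
this row have conditional entropy at least $(b+2)\log 2 - K/a_0$. By subadditivity and
exchangeability, the pair of entries in columns $b+1$ and $b+2$ has conditional entropy at least
$2 \log 2 - 2K/(a_0 b)$. By Pinsker's inequality, the average total variation distance from
its conditional distribution to the uniform one is at most
$$
  \tau := C \sqrt{K/(a_0 b)} \le C n^{-0.2} \sqrt{\log n} .
$$
Suppose two variables of the kind described in Lemma~\ref{lattice}(3) can be coupled, given $\PP$,
so that they differ with probability $O(\tau)$. By Fano's inequality their entropies $H_\PP$ differ
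by at most $C\tau n \log n + \log 2 = O(\e)$.

For $j = 1,2$, let $\theta_j = 1 - 2\pr{\xi}{e_{b+j}}$ and $V_j = \theta_j \widehat{e}_{b+j}$.
Adding $\theta_j e_{b+j}$ to $\xi$ switches one entry between $0$ and $1$. Let $\xi^\circ$ be
$\xi$ with its entries in columns $1,\ldots,b$ of $M$ set to zero. Switching changes the joint
distribution of $\xi^\circ$ and the kept matrix by at most $2\tau$. Also,
$\widehat{\xi} - \widehat{\xi^\circ}$ is determined by $\PP$ and $b$ binary digits. Therefore
\begin{equation}  \label{switch}
  H_\PP(\widehat{\xi} + V_j) \le g + O(\e), \qquad j = 1,2.
\end{equation}
Since $(\theta_1,\theta_2)$ is nearly uniform given the kept matrix, we also have
\begin{equation}  \label{V and U}
  H_\PP(V_1 - V_2), \; H_\PP(V_2 - U_1) \, = \, H_\PP(U_1 - U_2) + O(\e).
\end{equation}

Apply \eqref{triangle} to $V_1, V_2, -\widehat{\xi}$. By \eqref{switch} and \eqref{V and U},
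$$
  H_\PP(U_1 - U_2) \le g + O(\e).
$$
On the other hand, $H_\PP(U_1 - U_2) \ge H_\PP(U_1 \mid U_2) \ge h - O(\e)$. This proves
\eqref{monotone}.

\smallskip
{\em Step 3: binary combinations.} Let $\delta := |\gamma| + \e$. For an integer combination $Z$ of
$\widehat{\xi}_1, \ldots, \widehat{\xi}_k, U_3$, define
$$
  \cost(Z) := H_\PP(Z + U_1) - h .
$$
By symmetry, $U_1$ can be replaced here with $\pm U_2$. Step~2 shows that
$\cost(U_3) \le C\delta$. Applying \eqref{triangle} to $\widehat{\xi}, -U_1, -V_2$ gives
$$
  H_\PP(\widehat{\xi} + U_1) \le H_\PP(\widehat{\xi} + V_2) + H_\PP(V_2 - U_1) - h + O(\e)
  \le h + C\delta .
$$
So $\cost(\widehat{\xi}_j) \le C\delta$ for all $j \le k$. We claim that
\begin{equation}  \label{cost rules}
  \cost(Z+Z') \le \cost(Z) + \cost(Z') + C\delta, \qquad
  \cost(2Z) \le \cost(Z) + C\delta .
\end{equation}
Indeed, \eqref{triangle} for $Z+U_1, -Z', U_2$ and \eqref{three} for $Z, U_1, -U_2$ give
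\begin{align*}
  H_\PP(Z + Z' + U_1) &\le H_\PP(Z + U_1 - U_2) + H_\PP(Z' + U_2) - h + O(\e), \\
  H_\PP(Z + U_1 - U_2) &\le H_\PP(Z + U_1) + H_\PP(U_1 - U_2) - h + O(\e).
\end{align*}
This proves the first inequality in \eqref{cost rules}, and hence $\cost(2U_3) \le C\delta$.
Next, \eqref{triangle} for $2Z, -U_1, -2U_2$ gives
$$
  H_\PP(2Z + U_1) \le H_\PP(2Z + 2U_2) + H_\PP(2U_2 - U_1) - h + O(\e).
$$
The first two terms on the right equal $h + \cost(Z)$ and $h + \cost(2U_3)$. This proves the
second inequality.

Let $y := \sum_{j=1}^k 2^{j-1} \xi_j$. By Horner's scheme and \eqref{cost rules},
$\cost(\widehat{y}) \le Ck\delta$. Hence
\begin{equation}  \label{y upper}
  H_\PP(\widehat{y}) \le H_\PP(\widehat{y} \mid U_1) + O(\e)
  \le H_\PP(\widehat{y} + U_1) + O(\e) \le h + Ck\delta .
\end{equation}

\smallskip
{\em Step 4: a direct count.} Let $\FF$ denote the kept matrix, which determines $\PP$.
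The vector $y$ determines $\xi_1, \ldots, \xi_k$, which are its binary digits. By \eqref{Kj},
$$
  H(y \mid \FF) \ge kN \log 2 - 2kK/a_0 .
$$
In the regular case, $\widehat{y}$ determines $y$ modulo the row lattice of $B$. Let $D$ be the
largest absolute value of an $R \times R$ minor of $B$, and project onto the corresponding $R$
coordinates. The projection is injective on each coset of the row lattice. The projected lattice
has a fundamental parallelepiped of volume $D$ inside $[0,n]^R$. So a coset contains at most
$(2^k+n)^R/D \le e \, 2^{kR}/D$ points of $[0,2^k)^N$.

By the Cauchy--Binet formula, $D^2 \ge \binom{N}{d}^{-1} \prod_{i \le R} s_i(B)^2$.
We have $s_i(B) \ge n^{-4}$ by completeness, and $s_i(B) \ge s_{i+5T}(M)$ by interlacing.
By Lemma~\ref{defect}, outside a negligible event at most $T$ singular values of $M$ are below
$n^{-2}$. Thus $\log D \ge \Lambda(M) - CT \log n$, and
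$$
  H_\PP(\widehat{y}) \ge H(y \mid \FF) - H(y \mid \widehat{y}, \FF)
  \ge \E \Lambda(M) - CT \log n .
$$
Together with \eqref{y upper} and \eqref{F via h}, this proves \eqref{full entropy}.
\end{proof}

\section{The entropy of the inverse}  \label{s: inverse}

Let $G = M^{-1}$. From here on, $e_1, \ldots, e_n$ is the standard basis of $\R^n$. Let $X_b$ be
$X$ with the rows $e_1^t, \ldots, e_b^t$ appended, and let $Y_a$ be $Y$ with the columns
$e_1, \ldots, e_a$ appended. Up to fixed signs, the members of $\DD(n,n,a,b)$ are the bordered
determinants
\begin{equation}  \label{bordered}
  \det \begin{pmatrix} 0 & X' \\ Y' & M \end{pmatrix} = \pm \det M \cdot \det (X' G Y'),
\end{equation}
where $X'$ consists of some rows of $X_b$, and $Y'$ of equally many columns of $Y_a$.
So $\DD(n,n,a,b)$ and the pair $(\det M, \, X_b G Y_a)$ determine each other.

Let $\ZZ$ be the Smith normal form of $M$. It takes at most $x \le n^n$ values, since an
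integer $j \ge 1$ has at most $2^j$ partitions.

\begin{proposition}[Entropy of a row of the inverse]  \label{inverse}
  There is an integer $m \in [2a_0, 3a_0]$ such that, with $W$ denoting the upper left $m \times m$
  corner of $M$,
  $$
  H \big( e_m^t G Y_m \mid X_{m-1} G Y_m, \, W, \, \ZZ \big) \ge \E \Lambda(M) - C\eta .
  $$
\end{proposition}

\begin{proof}
Let $\langle \cdot \rangle$ denote the average over $a_0 \le a < 2a_0$ and $b_0 \le b < 2b_0$.
Put $f(r) := \langle F(r,r,a+1,b) \rangle$. For $n - 2T \le r \le n - a_0$, let
\begin{align*}
  \gamma_r &:= F(r+1,r+1,a+1,b) - F(r,r+1,a,b+1), \\
  \gamma'_r &:= F(r+1,r,b+1,a) - F(r,r,b,a+1).
\end{align*}
Both are covered by Proposition~\ref{doubling}, the second with the roles of $a$ and $b$
exchanged. By \eqref{transpose} and \eqref{monotone},
\begin{equation}  \label{levels}
  f(r+1) - f(r) = \langle \gamma_r \rangle + \langle \gamma'_r \rangle, \qquad
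  \langle \gamma_r \rangle, \, \langle \gamma'_r \rangle \ge - C n^{0.8} \log^2 n .
\end{equation}
By Lemma~\ref{lattice}, $0 \le f \le C b_0 n \log n$. So there is $r \in [n-2T, n-T]$ with
$f(r+1) - f(r) \le C b_0 n \log n / T$. For this $r$, \eqref{levels} and \eqref{monotone} give
$\langle |\gamma_r| \rangle \le C n^{0.9} \log n$. Then \eqref{full entropy} yields
$$
  f(r+1) = \langle F(r,r+1,a,b+1) \rangle + \langle \gamma_r \rangle
  \ge \langle b \rangle \big( \E\Lambda(M) - C\eta \big).
$$
By \eqref{levels}, in passing from $r+1$ to $n-a_0$ the function $f$ loses at most
$CT n^{0.8} \log^2 n \le C b_0 \eta$. Hence for some $a$ and $b$ in our ranges,
$$
  F(n-a_0, n-a_0, a+1, b) \ge b \big( \E\Lambda(M) - C\eta \big).
$$
Adding the remaining $a_0$ rows and columns as marked lines only enlarges the list of minors.
So the same lower bound holds for $F(n,n,m,b')$, where $m = a+1+a_0$ and $b' = b+a_0$.

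Let $u_j = e_j^t G Y_m$, let $w_j$ consist of the first $m$ entries of column $j$ of $M$, and put
$$
  h_j := H \big( u_j, w_j \mid X G Y_m, \, \ZZ, \, (u_i, w_i)_{i<j} \big).
$$
This sequence is nonincreasing by exchangeability of the columns. By Lemma~\ref{lattice},
$h_1 \le Cn \log n$ and $H(XGY_m, \ZZ) \le Cmn \log n$. Therefore
$$
  b \big( \E\Lambda(M) - C\eta \big) \le F(n,n,m,b')
  \le Cmn \log n + \sum_{j=m}^{b'} h_j \le Cmn \log n + b' h_m .
$$
Since $m/b \le C n^{-0.1}$ and $b'/b = 1 + O(n^{-0.1})$, we get $h_m \ge \E\Lambda(M) - C\eta$.
The entropy in the statement is at least $h_m - m \log 2$.
\end{proof}

\section{Compression by resampling}  \label{s: compression}

We fix $m$ from Proposition~\ref{inverse} and put $\kappa = q+m$. Let $\OO$ denote the entries of
$M$ outside the corner $W$. Let $M'$ be a conditionally independent copy of $M$ given $\OO$,
independent of the padding. Then $M'$ is uniform in $\SS$, and it differs from $M$ only in the
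corner. We write $W', G', \ZZ'$ for its corner, inverse and Smith form. Let
$$
  \Delta := (M' - M) e_m .
$$
This vector has entries in $\{-1,0,1\}$ and is supported on the first $m$ coordinates.
We call it {\em spread} if at least $m/4$ of its entries are nonzero.

\begin{lemma}[Resampling]  \label{resampling}
  We have $I(W'; M,X,Y) \le K$, and $\Delta$ is spread with probability at least
  $1 - Cn^{-0.4} \log n$.
\end{lemma}

\begin{proof}
We have $H(W' \mid \OO) = H(M) - H(\OO) \ge m^2 \log 2 - K$. Given $\OO$, the corner $W'$ is
independent of $M,X,Y$. This proves the first claim.

Let $w$ and $w'$ be the last columns of $W$ and $W'$. By subadditivity and exchangeability,
$H(w' \mid \OO, w) = H(w' \mid \OO) \ge m \log 2 - K/m$. A Hamming ball of radius $m/4$ has at most
$2^m e^{-m/8}$ points. So if $\theta$ is the probability that $\Delta$ is not spread, then
$H(w' \mid \OO, w) \le (m+1) \log 2 - \theta m/8$. Compare the two bounds.
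\end{proof}

\subsection{Measuring degeneracy}

The equation $\det M' = \pm x$ is less informative when $\Delta$ is close to the column lattice of
$M'$, in the real sense or modulo some prime. We now measure this. For a place $\nu$ and
$i \le \kappa$, let $g_{\nu,i} := \max(1, s_{\nu,i}(G'))$, and define a norm on $\Q_\nu^n$ by
$$
  \NN_{\nu,i}(z) := \min \big\{ \max \big( \|y\|_\nu, \, \|w\|_\nu / g_{\nu,i} \big) : \;
    z = y + M'w \big\}.
$$
If $\Delta$ is spread, let $\l_{p,i} := 1/\NN_{p,i}(\Delta)$, and let $\l_{\infty,i}$ be the
smallest power of $2$ that is at least $\max(1, 1/\NN_{\infty,i}(\Delta))$. If $\Delta$ is not
spread, let all $\l_{\nu,i} := 1$. Put
$$
  L := \sum_{\nu} \sum_{i \le \kappa} \log \l_{\nu,i} .
$$
For $\Delta \ne 0$ we have $1 \le \|\Delta\|_\nu \lesssim_\nu 1$, and also
$\|M'\|_\nu \lesssim_\nu 1$. It follows that in all cases
\begin{equation}  \label{lambda bounds}
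  1 \le \l_{\nu,i} \lesssim_\nu g_{\nu,i}, \qquad
  \NN_{\nu,i}(\Delta) \lesssim_\nu 1/\l_{\nu,i} .
\end{equation}
The Smith form shows that $\prod_{p,i} g_{p,i} \le x$. Since $x = \prod_j s_j(M')$, we get
\begin{equation}  \label{product g}
  \prod_{\nu} \prod_{i \le \kappa} g_{\nu,i}
  \le \prod_{j \le n-\kappa} s_j(M') \prod_{j > n-\kappa} \max(1, s_j(M'))
  \le n^{3\kappa} e^{\Lambda(M')} .
\end{equation}

The array $\l = (\l_{\nu,i})$ is cheap to describe:
\begin{equation}  \label{describe lambda}
  H(\l) \le \tfrac12 \E L + O(\eta).
\end{equation}
Indeed, each $\l_{\infty,i}$ takes $O(n \log n)$ values, so these numbers contribute
$O(\kappa \log n)$. For a prime $p$, the $\l_{p,i}$ form a nonincreasing sequence of powers of
$p$, and they equal $1$ unless $p$ divides $x$. The sum of $\prod_{p,i} \l_{p,i}^{-1/2}$ over all
such arrays is at most
$$
  \prod_{p \mid x} \prod_{j \ge 1} (1 - p^{-j/2})^{-1}
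  \le \exp \Big( C \sum_{p \mid x} p^{-1/2} \Big) \le \exp \big( C \sqrt{n \log n} \big),
$$
because $x$ has $O(n \log n)$ prime divisors. Now \eqref{describe lambda} follows from Gibbs'
inequality.

\subsection{Compressing a row}

\begin{lemma}[Row of the inverse]  \label{row}
  $\E \Lambda(M) \le K + \frac32 \E L + C\eta$.
\end{lemma}

\begin{proof}
Let $u = e_m^t G Y_m$ and $\FF = (X_{m-1} G Y_m, W, \ZZ)$. By Proposition~\ref{inverse} and
Lemma~\ref{resampling},
\begin{equation}  \label{row start}
  \E\Lambda(M) - C\eta \le H(u \mid \FF) \le K + H(u \mid \FF, W').
\end{equation}

If $\Delta$ is spread, let $j$ be its first nonzero coordinate and put
$P := I - \Delta_j \Delta e_j^t$, so that $P\Delta = 0$. The matrix $PM'$ is an integer
perturbation of $M'$ of rank one, its entries are bounded by $2$, and it is independent of $X$.
By Lemmas~\ref{defect} and~\ref{padding}, the matrix $((PM')^t, X^t)$ is complete outside a
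negligible event. Then
\begin{equation}  \label{control w}
  \|w\|_\nu \lesssim_\nu \max \big( \|PM'w\|_\nu, \|Xw\|_\nu \big)
  \qquad \text{for all $\nu$ and all $w \in \Q_\nu^n$}.
\end{equation}
Call an outcome good if $\Delta$ is spread and \eqref{control w} holds. We reveal whether the
outcome is good, the signs of $\det M$ and $\det M'$, and the array $\l$. By
Lemmas~\ref{lattice}(3) and~\ref{resampling}, the outcomes that are not good contribute
$O(n^{0.6} \log^2 n)$ to the bound \eqref{encoding} for $H(u \mid \FF, W')$. We will show that for
a good outcome,
\begin{equation}  \label{row count}
  \text{there are at most $n^{C\kappa} e^L$ possible values of $u$.}
\end{equation}
The lemma then follows from \eqref{row start}, \eqref{encoding} and \eqref{describe lambda}.
Below, ``known'' means determined by $\FF$, $W'$ and the revealed data.

\smallskip
{\em Step 1: reduction to one vector.} Adding a number to an entry whose row and column are both
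marked changes each minor in the list $\DD$ by a multiple of another minor in the list.
The hybrid matrix $M^\circ := M' - \Delta e_m^t$ differs from $M$ only in the first $m$ rows and
first $m-1$ columns, by known amounts. So the list $\DD(n,n,m,m-1)$ is known for $M^\circ$.

Let
$$
  v := X_{m-1} G' \Delta, \qquad Z := X_{m-1} G' Y_m .
$$
Taking $w = G'\Delta$ in \eqref{control w} shows that $v \ne 0$. A bordered determinant as in
\eqref{bordered} which has $\Delta$ among its border columns takes the same value for $M'$ and for
$M^\circ$, by a column operation. Also, $\Delta$ is a known combination of columns of $Y_m$.
Borders of width one now show that $v$ is known. Borders of width two show that
$v \wedge Zy$ is known for every $y$. Hence
$$
  Z = Z^* + v z^t
$$
with a known rational matrix $Z^*$ and an unknown vector $z \in \Q^\kappa$.

The vector $z$ determines $u$. Indeed, the Sherman--Morrison formula gives the identity
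$$
  X_{m-1} \adj(M^\circ) Y_m = (\det M^\circ) \, Z + (\det M') \, v \, (e_m^t G' Y_m),
$$
which holds for singular $M^\circ$ as well. Its left side and both determinants are known.
So $Z$ determines $e_m^t G' Y_m$. Hence it determines $\DD(n,n,m,m)$ for $M'$, and therefore
for $M$.

\smallskip
{\em Step 2: counting.} Fix a place $\nu$, and let $j$ now be an index that maximizes
$|v_j|_\nu$. Put
$$
  z_\nu^t := e_j^t Z / v_j, \qquad \overline{Z} := Z - v z_\nu^t = (I - v e_j^t / v_j) Z .
$$
Both $z_\nu - z$ and $\overline{Z}$ are known, and
$s_{\nu,i}(\overline{Z}) \lesssim_\nu g_{\nu,i}$. So there is a known isometry with columns
$y_1, \ldots, y_\kappa$ such that $\|\overline{Z} y_i\|_\nu \lesssim_\nu g_{\nu,i}$. Let
$$
  w := G' \big( Y_m y_i - (z_\nu^t y_i) \Delta \big).
$$
Then $X_{m-1} w = \overline{Z} y_i$ and $PM'w = P Y_m y_i$. By \eqref{control w},
$\|w\|_\nu \lesssim_\nu g_{\nu,i}$. The decomposition
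$(z_\nu^t y_i) \Delta = Y_m y_i - M'w$ now shows that
$|z_\nu^t y_i|_\nu \, \NN_{\nu,i}(\Delta) \lesssim_\nu 1$. Therefore
$$
  |z_\nu^t y_i|_\nu \lesssim_\nu \l_{\nu,i} \qquad \text{for all $\nu$ and all $i \le \kappa$}.
$$
Lemma~\ref{boxes} gives \eqref{row count}.
\end{proof}

\subsection{Compressing a column}

It remains to show that $L$ is small. If it were large, then $\Delta$ would let us compress a
column of $G'$, and Proposition~\ref{inverse} forbids this.

\begin{lemma}[Column of the inverse]  \label{column}
  $\E L \le C\eta$.
\end{lemma}

\begin{proof}
Let $\FF' = (X_m G' Y_{m-1}, W', \ZZ')$. The transpose of Proposition~\ref{inverse}, applied to
$M'$, gives
\begin{equation}  \label{column start}
  H(X_m G' e_m \mid \FF') \ge \E\Lambda(M) - C\eta .
\end{equation}
Let $(\widetilde{\Delta}, \widetilde{\l}, \widetilde{L})$ equal $(\Delta, \l, L)$ if
$\Delta_m \ne 0$, and $(e_m, 1, 0)$ otherwise. Then \eqref{lambda bounds} and
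\eqref{describe lambda} hold for these variables too. Permuting the first $m$ rows of $M$ and $M'$
simultaneously preserves their joint distribution and the value of $L$. Since $L = 0$ unless
$\Delta$ is spread,
\begin{equation}  \label{L tilde}
  \E \widetilde{L} = \frac1m \sum_{j \le m} \E \, L \, \mathbf{1}_{\{\Delta_j \ne 0\}}
  \ge \frac14 \, \E L .
\end{equation}

We reveal $\widetilde{\Delta}$, the array $\widetilde{\l}$, and the numbers $g_{\infty,i}$ within
factors of $2$. This has entropy at most $\frac12 \E\widetilde{L} + O(\eta)$. The numbers $g_{p,i}$
are determined by $\ZZ'$. As $\widetilde{\Delta}_m \ne 0$, the column $X_m G' e_m$ is now determined
by $v := X_m G' \widetilde{\Delta} \in \Q^\kappa$. Outside a negligible event $(M',Y)$ is
complete, and we assume this.

Fix $\nu$ and $i \le \kappa$. By \eqref{lambda bounds}, $\widetilde{\Delta} = y + M'w$ with
$$
  \|y\|_\nu \lesssim_\nu 1/\widetilde{\l}_{\nu,i}, \qquad
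  \|w\|_\nu \lesssim_\nu g_{\nu,i}/\widetilde{\l}_{\nu,i} .
$$
By completeness, $y = M'w' + Y\beta$ with $\|w'\|_\nu, \|\beta\|_\nu \lesssim_\nu \|y\|_\nu$. Thus
$$
  v = Z_0 \beta + X_m (w + w'), \qquad \text{where } Z_0 := X_m G' Y \text{ is known}.
$$
There is a known isometry $U_\nu$, independent of $i$, such that row $i$ of $U_\nu Z_0$ has norm
$s_{\nu,i}(Z_0) \lesssim_\nu g_{\nu,i}$. Hence
$|(U_\nu v)_i|_\nu \lesssim_\nu g_{\nu,i}/\widetilde{\l}_{\nu,i}$. By Lemma~\ref{boxes} and
\eqref{product g}, there are at most $n^{C\kappa} \exp(\Lambda(M') - \widetilde{L})$ possible
values of $v$. So \eqref{encoding} gives
$$
  H(X_m G' e_m \mid \FF') \le \E\Lambda(M) - \tfrac12 \E\widetilde{L} + O(\eta).
$$
Compare this with \eqref{column start} and use \eqref{L tilde}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t: cost}]
Combine Lemmas~\ref{row} and~\ref{column}.
\end{proof}

\section{Completion of the proof}  \label{s: completion}

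We first check that conditioning cannot make $\Lambda(M)$ much smaller than its usual value.

\begin{lemma}[Volume]  \label{volume}
  In the setting of Theorem~\ref{t: cost}, if $K \le n \log n$, then
  $\E \Lambda(M) \ge \log ( 2^{-n} \sqrt{n!} ) - C\eta$.
\end{lemma}

\begin{proof}
Let $d_j$ be the distance from row $j$ to the span of the previous rows, and let
$\phi_j := (\frac12 \sqrt{n-j+1} - d_j)_+$. If row $j$ were uniform given the previous rows, then
Lemma~\ref{distance} would bound the conditional expectation of $\exp(c\phi_j^2)$ by $C$.
The variational inequality for relative entropy therefore gives $\E \phi_j^2 \le C(K_j + 1)$. So
$\sum_j \E \phi_j^2 \le Cn \log n$.

Let $J := \{ j \le n-T : \, \phi_j \le n^{0.3} \}$. Then $\E(n - |J|) \le 2T$, and
$$
  \log d_j \ge \log \big( \tfrac12 \sqrt{n-j+1} \big) - Cn^{-0.15} \qquad \text{for } j \in J.
$$
The volume spanned by the rows in $J$ is at least $\prod_{j \in J} d_j$ and at most
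$s_1(M) \cdots s_{|J|}(M)$. Hence
$$
  \Lambda(M) \ge \sum_{j \in J} \log d_j - 2(n - |J|) \log n
  \ge \log ( 2^{-n} \sqrt{n!} ) - Cn^{0.85} - 3(n - |J|) \log n .
$$
Take expectations.
\end{proof}

From now on $M$ is a {\em uniform} $n \times n$ matrix with entries $0$ and $1$. It is enough to
prove both theorems for $M$. Indeed, let $A$ be a random sign matrix of size $n+1$, and change the
signs of its rows and columns so that the first row and column consist of ones. The result is
$$
  Q \begin{pmatrix} 1 & 0 \\ 0 & -2M \end{pmatrix} Q^t, \qquad
  Q = I + (\mathbf{1} - e_1) e_1^t ,
$$
where $M$ is uniform and $\mathbf{1}$ is the vector of ones. Since $\det Q = 1$ and
$\|Q^{-1}\| \le 2\sqrt{n}$,
$$
  |\det A| = 2^n |\det M|, \qquad s_{n+1}(A) \ge \frac{\min(1, s_n(M))}{4n} .
$$
The polynomial factors lost in this reduction are absorbed by $e^{C\eta}$.

\begin{proof}[Proof of Theorem~\ref{t: det}]
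Let $x$ be a positive integer with $\P(|\det M| = x) = e^{-K} > 0$. If $K > n \log n$, there is
nothing to prove. Otherwise, apply Theorem~\ref{t: cost} and Lemma~\ref{volume} to the set of all
$0/1$ matrices with determinant $\pm x$. They give
$K \ge \log(2^{-n}\sqrt{n!}) - C\eta$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t: sn}]
For integers $x \ge 1$ and $j$, the set of matrices with $|\det M| = x$ and
$\lfloor \Lambda(M) \rfloor = j$ has the symmetries required in Theorem~\ref{t: cost}. Hence
$$
  \P \big( |\det M| = x, \; \lfloor \Lambda(M) \rfloor = j \big) \le e^{-j + C\eta} .
$$
If $0 < s_n(M) \le \e$ and $\lfloor \Lambda(M) \rfloor = j$, then
$$
  1 \le |\det M| \le \e \prod_{i<n} s_i(M) \le \e n^2 e^{j+1} .
$$
There are at most $\e n^2 e^{j+1}$ integers $x$ in this range, and $O(n \log n)$ possible values
of $j$. Summing over $x$ and $j$ gives
$\P(0 < s_n(M) \le \e) \le C \e n^3 (\log n) e^{C\eta}$, as required.
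\end{proof}

\end{document}
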